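\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\define}[1]{\textbf{#1}}

\title{Large Cartesian powers of expansive principal algebraic actions are Bernoulli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that all sufficiently large Cartesian powers of a faithful expansive principal algebraic action of an infinite sofic group are isomorphic to Bernoulli shifts. The same holds over every countably infinite group when the Fuglede--Kadison determinant exceeds one. For this purpose we introduce a class of finite entropy extensions, obtained by observing Gaussian fields through partitions of unity made of Gaussian functions, and show that they become relatively Bernoulli after adding arbitrarily little entropy. As applications, we classify the large powers of these actions over sofic groups, and we show that every integer matrix which is invertible over the group von Neumann algebra defines a Bernoulli action once it is multiplied by a large integer.
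\end{abstract}

\noindent\textbf{Key words and phrases:} algebraic actions, expansive actions, Bernoulli shifts, homoclinic points, non-amenable groups, Fuglede--Kadison determinant.

\smallskip
\noindent\textbf{MSC2020:} \textit{Primary:} 37A35, 22D40. \textit{Secondary:} 37A15, 60G15.

\section{Introduction}

An action of a countable group $G$ by automorphisms of a compact abelian group preserves the Haar measure, and it is a basic problem to decide when it is isomorphic to a Bernoulli shift. For $G=\ZZ^d$ this was solved by Rudolph and Schmidt~\cite{RS}. Their proof relies on Ornstein theory, which extends to amenable groups~\cite{OW} but not in general: over a Kazhdan group even a factor of a Bernoulli shift need not be Bernoulli~\cite{Popa}. Here we develop a way of constructing isomorphisms which works over every countably infinite group, and we apply it to principal algebraic actions.

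Let $\TT=\RR/\ZZ$ and $f\in M_n(\ZZ G)$. The \define{principal algebraic action} defined by $f$ is the left shift on
\[X_f=\{x\in(\TT^n)^G: xf^*=0\},\]
equipped with its Haar measure. It is expansive exactly when $f$ is invertible in $M_n(\ell^1(G))$, see~\cite{DS,CL}. It is \define{faithful} if only the identity of $G$ acts trivially, which is necessary for any of its powers to be a nontrivial Bernoulli shift. We write $\det f$ for the Fuglede--Kadison determinant of $f$. Our main result reads as follows.

\begin{theorem}\label{T-main}
Let $G$ be a countably infinite group and let $f\in M_n(\ZZ G)$ be such that $G\curvearrowright X_f$ is expansive and faithful. Suppose that either
\begin{enumerate}
\item $G$ is sofic, or
\item $\det f>1$.
\end{enumerate}
Then, for all sufficiently large $k$, the diagonal action on $(X_f)^k$ and the principal action on $X_{f^k}$ are isomorphic to a Bernoulli shift with finite base entropy.
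\end{theorem}

For non-amenable groups, earlier isomorphism theorems concern polynomials with one dominant coefficient and use an order on the group. Lind and Schmidt~\cite{LS} showed that $3-a-b$ defines a Bernoulli action of the free group on $a,b$, and extended this to indicable groups. Li and Liu~\cite{LL} treated lopsided polynomials satisfying an orderability condition, after Hayes~\cite{HayesH} had shown that such actions are factors of Bernoulli shifts. For general expansive $X_f$, the sofic entropy equals $\log\det f$~\cite{BowenE,HayesD}, and the action is weakly contained in a Bernoulli shift~\cite{HayesW}. Theorem~\ref{T-main} needs no assumption on the coefficients of $f$ and no order on $G$.

Whether $X_f$ itself is Bernoulli is asked in~\cite[Section 8]{LS} already for lopsided $f$. Theorem~\ref{T-main} answers the eventual form of this question for all faithful expansive principal actions of sofic groups. We do not settle the case $k=1$.

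The main step is a stable isomorphism theorem with no hypothesis on the group. Let $B_t$ be the Bernoulli shift with base entropy $t\in[0,\infty)$, which is unique up to isomorphism by Seward's theorem~\cite{Seward}. Let $\mathcal{L}G$ be the group von Neumann algebra.

\begin{theorem}\label{T-stable}
There is an absolute constant $C_0$ with the following property. Let $G$ be a countably infinite group, let $f\in M_n(\ZZ G)$ be invertible in $M_n(\mathcal{L}G)$, and let $\varepsilon>0$. Then there are $s,t\in[0,\infty)$ such that
\[X_f\times B_s\cong B_t,\qquad |t-s-\log\det f|\le\varepsilon,\qquad s\le n\log\big(C_0(1+\|f^{-1}\|)\big).\]
\end{theorem}

The finiteness of $s$ is the point. For expansive $X_f$ it is easy to see that $X_f\times(\TT^n)^G\cong(\TT^n)^G$, but this says nothing about finite powers. Once $s$ is finite, we use a homoclinic point to find $B_s$ as a direct factor of a power of $X_f$. Theorem~\ref{T-main} then follows by the argument which shows that large multiples of a stably free module are free~\cite{Lam}.

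To prove Theorem~\ref{T-stable} we construct a common extension of $X_f$ and a Bernoulli shift by adding Gaussian noise to a lattice, in the spirit of lattice smoothing~\cite{MR} and of the $\ell^2$-convolutions in~\cite{HayesW,HayesH}. From either side, this extension consists of discrete observations of a Gaussian field. Such observations can be simulated with small error by independent variables. We arrange that the record of the errors again consists of observations of the same kind, now with small entropy. The simulation can therefore be repeated back and forth, as in Elliott's intertwining argument~\cite{Elliott}.

Section~\ref{S-pre} collects background. In Section~\ref{S-obs} we introduce Gaussian observations, and in Section~\ref{S-iso} we show that they are stably Bernoulli. Theorem~\ref{T-stable} is proved in Section~\ref{S-alg}. In Section~\ref{S-hom} we pass from homoclinic points to Bernoulli direct factors. Section~\ref{S-app} contains the proof of Theorem~\ref{T-main} and two further consequences.

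\section{Preliminaries}\label{S-pre}

From now on $G$ is a countably infinite group with identity $e$.

\subsection{Systems and Bernoulli extensions}

A \define{system} is a measure-preserving action of $G$ on a standard probability space. Free means essentially free, and factors are identified with invariant $\sigma$-algebras. A \define{field} is a family $\xi=(\xi_g)_{g\in G}$ of random variables with $\xi_g(z)=\xi_e(g^{-1}z)$. We write $W\vee\xi$ for the factor generated by a factor $W$ and all the $\xi_g$. An event $S$ determines the random set $\{g:g^{-1}z\in S\}$, which we also call $S$. The letter $H$ denotes Shannon entropy.

An extension $Z\to W$ is \define{Bernoulli of entropy $t$} if $Z=W\vee b$ for an i.i.d.\ field $b$ which is independent of $W$ and has $H(b_e)=t$. A finite or infinite succession of Bernoulli extensions with summable entropies is Bernoulli, and the entropies add.

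We need a special case of Thouvenot's theorem that relatively very weak Bernoulli processes are relatively Bernoulli~\cite{Thouvenot}; see also~\cite{Kieffer,Austin}. Let $\varphi$ be an ergodic automorphism, $\mathcal W$ an invariant $\sigma$-algebra, and $o$ a finite-valued variable such that the $o\circ\varphi^i$, $i\in\ZZ$, are independent given $\mathcal W$. Then there is an i.i.d.\ process $(b\circ\varphi^i)$, independent of $\mathcal W$ and with $H(b)=H(o\mid\mathcal W)$, which together with $\mathcal W$ generates the same $\sigma$-algebra as $(o\circ\varphi^i)$. We transfer this to $G$ through the full group, following~\cite{BowenO,Seward}.

\begin{lemma}\label{L-indep}
Let $W$ be free and ergodic. Let $o$ be a countably valued field on an extension of $W$, whose coordinates are independent given $W$. If $t=H(o_e\mid W)$ is finite, then $W\vee o\to W$ is Bernoulli of entropy $t$.
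\end{lemma}

\begin{proof}
Suppose first that $o$ is finite-valued. Take an ergodic element $\varphi$ of the full group of $W$~\cite[Theorem 3.5]{Kechris}. By freeness it lifts to $W\vee o$. It is ergodic on the $\sigma$-algebra generated by $W$ and the $o_e\circ\varphi^i$, since this is a factor of the product of $(W,\varphi)$ with a Bernoulli automorphism. Let $b_e$ be given by Thouvenot's theorem. Given $W$, the orbits of $\varphi$ partition $G$ into lines. On each line $b$ is i.i.d., and $b$ and $o$ determine each other. Distinct lines are independent. Hence the field $b$ is as required.

If $o$ takes values in $\NN$, adjoin the indicator fields of $\{o_e=1\},\{o_e=2\},\dots$ in turn. Each has independent coordinates given the preceding factor. That factor is ergodic, being a factor of the product of $W$ with a Bernoulli shift. The entropies add up to $t$.
\end{proof}

\subsection{Operator fields and determinants}

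An \define{operator field} over $W$ is a bounded measurable family of operators $A(w)\colon\ell^2(G,\RR^d)\to\ell^2(G,\RR^{d'})$ with $A(hw)_{hg,hg'}=A(w)_{g,g'}$. When $d=d'$ put $\tau(A)=\EE\tr A_{e,e}$ and $\det A=\exp\tau(\log|A|)\in[0,\infty)$. We use the following standard properties~\cite{FK}. The determinant is multiplicative, invariant under adjoints, monotone on positive fields and continuous along decreasing sequences of them. Moreover $\det(1-AA^*)=\det(1-A^*A)$ if $\|A\|<1$. For positive invertible $A$, Jensen's inequality in an eigenbasis of $A_{e,e}$ gives
\begin{equation}\label{E-jensen}
\log\det A\le\EE\log\det(A_{e,e}),
\end{equation}
with equality if $A$ is block diagonal.

For $f\in M_n(\ZZ G)$ we let $T$ denote the map $y\mapsto yf^*$ on $(\RR^n)^G$, $(\TT^n)^G$ or $\ell^2(G,\RR^n)$. Thus $X_f=\ker T$ and $\det f=\det T$. For $x\in(\TT^n)^G$ we let $\hat x$ be its lift with coordinates in $[0,1)$.

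\section{Gaussian observations}\label{S-obs}

\subsection{Channels}

A \define{Gaussian function} on $\RR^d$ is one of the form $v\mapsto c\,e^{-|L(v-v_0)|^2}$, where $c\ge0$ and $L$ is a possibly singular $d\times d$ matrix. Apart from zero, these are exactly the bounded exponentials of polynomials of degree at most two. The class is therefore closed under products, bounded quotients and affine substitutions.

\begin{definition}
A \define{channel} on $\RR^d$ is a countable family $V=(V_o)_o$ of Gaussian functions with $\sum_oV_o=1$. We regard $V(v)$ as a probability distribution on the outcomes $o$.
\end{definition}

Channels exist in abundance, by a greedy subtraction similar to that of~\cite{KO}.

\begin{lemma}\label{L-sum}
For each $d$ there are a constant $C_d$ and a function $\ell\ge0$ on $\ZZ_{\ge0}\times\ZZ^d$ with $\sum_\alpha e^{-\ell(\alpha)}\le1$ such that the following holds. If $M\ge1$ and $\phi>0$ is a $C^1$ function on $\RR^d$ with $|\nabla\phi|\le M\phi$, then $\phi=\sum_\alpha\phi_\alpha$ for Gaussian functions $\phi_\alpha$ satisfying
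\[\sum_\alpha\ell(\alpha)\phi_\alpha(u)\le C_d(1+M|u|)\phi(u).\]
\end{lemma}

\begin{proof}
For $v\in\RR^d$ and $i\in\ZZ^d$ write $r_i=|v-i|$. Fix $\kappa,\beta>0$ such that, for all $v$,
\[\kappa\sum_i(1+2r_i)e^{r_i-r_i^2}\le\frac12,\qquad \kappa\sum_ie^{-r_i-r_i^2}\ge\beta.\]
Put $\psi(u)=\kappa\sum_i\phi(i/M)e^{-|Mu-i|^2}$. With $v=Mu$ we have $e^{-r_i}\le\phi(i/M)/\phi(u)\le e^{r_i}$. Hence $\beta\phi\le\psi\le\phi/2$ and $|\nabla\psi|\le M\phi/2$. The remainder $\phi^{(1)}=\phi-\psi$ thus satisfies $0<\phi^{(1)}\le(1-\beta)\phi$ and $|\nabla\phi^{(1)}|\le3M\phi^{(1)}$. Iterating from $\phi^{(0)}=\phi$, we write $\phi$ as the sum of the functions
\[\phi_{(m,i)}(u)=\kappa\,\phi^{(m)}\big(i/(3^mM)\big)\,e^{-|3^mMu-i|^2}.\]
Take $\ell(m,i)=C'+m+(d+1)\log(1+|i|)$ with $C'$ large. With $v=3^mMu$ we have $\phi_{(m,i)}(u)\le\kappa(1-\beta)^m\phi(u)e^{r_i-r_i^2}$ and $\log(1+|i|)\le r_i+m\log3+M|u|$. Summing over $i$ and $m$ gives the estimate.
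\end{proof}

\begin{lemma}\label{L-circle}
There is a countable family $(\gamma_\lambda)$ of Gaussian functions on $\RR$ such that $\sum_\lambda\sum_{z\in\ZZ}\gamma_\lambda(u+z)=1$ for all $u$, and such that a pair $(\lambda,Y)$ with joint density $\gamma_\lambda(u)$ satisfies $0<H(\lambda)<\infty$, $\EE Y=0$ and $\EE Y^2<\infty$. The variance $\sigma_\lambda^2$ of $Y$ given $\lambda$ is at most $1$, and $\EE\log\sigma_\lambda>-\infty$.
\end{lemma}

\begin{proof}
Run the preceding proof with $d=M=1$ and $\phi=1$. Every $\phi^{(m)}$ is $1$-periodic, so the functions $\phi_{(m,i)}$ with $0\le i<3^m$ have the first property. Given $\lambda=(m,i)$, the mean lies in $[0,1)$ and the variance is $3^{-2m}/2$. The index $m$ has an exponential tail. It remains to translate the whole family so that $\EE Y=0$.
\end{proof}

Next we couple two uses of a channel at nearby inputs, in such a way that the coupling is again a channel.

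\begin{lemma}\label{L-couple}
Let $(a,y)$ be a random pair with $a$ countably valued and $y\in\RR^d$. Let $V^a$ be channels, draw $o$ from $V^a(y)$, and suppose that $H(o\mid a)<\infty$. For every $\delta>0$ there are $\eta>0$ and channels $Q^a$ on $\RR^d\times\RR^d$, whose outcome $j$ determines a pair $(o,\tilde o)$, with the following properties.
\begin{enumerate}
\item Under $Q^a(v,\tilde v)$ the laws of $o$ and $\tilde o$ are $V^a(v)$ and $V^a(\tilde v)$.
\item Suppose that $(a,\tilde y)$ has the same law as $(a,y)$, that $\EE|y-\tilde y|^2\le\eta$, and that $j$ is drawn from $Q^a(y,\tilde y)$. Then $\PP(o\ne\tilde o)$, $H(j\mid a,o)$ and $H(j\mid a,\tilde o)$ are at most $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We shall choose, in this order, a finite set $F$ of pairs $(a,o)$ of positive probability and numbers $\rho,\theta,\eta\in(0,1)$. We drop the superscript $a$ and let $F_a=\{o:(a,o)\in F\}$.

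For $o\in F_a$ write $V_o(v)=ce^{-|p|^2}$ and $V_o(\tilde v)=ce^{-|\tilde p|^2}$, where $p=L(v-v_0)$, $\tilde p=L(\tilde v-v_0)$ and $c\le1$. Put
\[u_o=\tfrac\theta2(p+\tilde p)-\tfrac1{2\theta}(p-\tilde p),\qquad \tilde u_o=\tfrac\theta2(p+\tilde p)+\tfrac1{2\theta}(p-\tilde p).\]
Then $|p|^2+|u_o|^2=|\tilde p|^2+|\tilde u_o|^2$, so we can define
\[\Gamma_o(v,\tilde v)=(1-\rho)V_o(v)e^{-|u_o|^2}=(1-\rho)V_o(\tilde v)e^{-|\tilde u_o|^2}.\]
Apply Lemma~\ref{L-sum} to $\phi(u)=1-(1-\rho)e^{-|u|^2}$ with $M=1/\rho$. Let $A_{o,\alpha}=V_o(v)\phi_\alpha(u_o)$ and $\tilde A_{o,\alpha}=V_o(\tilde v)\phi_\alpha(\tilde u_o)$. For $o\notin F_a$ let $\Gamma_o=0$ and use a single index $*$, with $A_{o,*}=V_o(v)$ and $\tilde A_{o,*}=V_o(\tilde v)$. In both cases
\[\Gamma_o+\sum_\alpha A_{o,\alpha}=V_o(v),\qquad \Gamma_o+\sum_\alpha\tilde A_{o,\alpha}=V_o(\tilde v).\]

The channel $Q$ has two kinds of outcomes. A \emph{success} is a symbol $o$; it has weight $\Gamma_o$, and then $\tilde o=o$. A \emph{failure} is a tuple $(o,\alpha,\tilde o,\tilde\alpha,N)$ with $N\in\ZZ_{\ge0}^{F_a}$; it has weight
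\[A_{o,\alpha}\,\tilde A_{\tilde o,\tilde\alpha}\,\Big(\sum_{b\in F_a}N_b\Big)!\prod_{b\in F_a}\frac{\Gamma_b^{N_b}}{N_b!}.\]
All these weights are Gaussian functions. Let $r=1-\sum_o\Gamma_o\ge\rho$. The $A$'s sum to $r$, so do the $\tilde A$'s, and the remaining factor sums over $N$ to $1/r$. This proves that $Q$ is a channel satisfying (1).

For (2), put
\[\sigma=\EE\sum_{o\in F_a}\big(V_o(y)|u_o|^2+V_o(\tilde y)|\tilde u_o|^2\big).\]
We have $|u_o|\le\theta|p|+\theta^{-1}|p-\tilde p|$ and $V_o(v)|p|^2\le1$, and likewise with tildes. Hence $\sigma\le C_F(\theta^2+\eta/\theta^2)$, where $C_F$ depends only on $F$. Let $\chi$ be the indicator of failure and $q=\EE\chi$. On success set $\alpha=\tilde\alpha=*$ and $N=0$. Since $\phi(u)\le\min(1,\rho+|u|^2)$,
\[q\le\PP((a,o)\notin F)+\rho+\sigma,\qquad \EE[\ell(\alpha);\alpha\ne*]\le C_d\big(\rho+\sigma+\sqrt\sigma/\rho\big).\]
Choosing the parameters in the stated order makes both bounds as small as we wish. By Gibbs' inequality, $H(\alpha)\le H(1_{\alpha\ne*})+\EE[\ell(\alpha);\alpha\ne*]$. So $H(\chi)$ and $H(\alpha)$ are small, and so is $H(\tilde\alpha)$ by symmetry.

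Write $\pi_{a,b}=\PP(o=b\mid a)$ and $q_a=\PP(\chi=1\mid a)$. Given $(a,y,\tilde y)$ and failure, $N_b$ has mean $\Gamma_b/r$. Hence $\EE[N_b\mid a]\le\pi_{a,b}$. Geometric laws maximize entropy on $\ZZ_{\ge0}$ for a given mean, so
\[H(N\mid a,\chi)\le\Psi:=\sum_a\PP(a)\sum_b\psi(\pi_{a,b},q_a),\]
where $\psi(\pi,x)=\pi\log(1+x/\pi)+x\log(1+\pi/x)$. The same bound holds for the vectors $(\chi1_{o=b})_b$ and $(\chi1_{\tilde o=b})_b$. The function $\psi$ increases in $x$, tends to $0$ as $x\to0$, and satisfies $\psi(\pi,1)\le\pi\log(1/\pi)+2\pi$. Since $q_a\le\min(1,q/\PP(a))$ and $H(o\mid a)<\infty$, dominated convergence shows that $\Psi\to0$ as $q\to0$, independently of $F$. Finally, $\PP(o\ne\tilde o)\le q$, and both conditional entropies in (2) are at most $H(\chi)+H(\alpha)+H(\tilde\alpha)+2\Psi$.
\end{proof}

\subsection{Observations and towers}

An $\RR^d$-valued field $y$ is \define{Gaussian over} a factor $W$ if its conditional law is almost surely Gaussian and its conditional covariance is a bounded operator field $K$. No integrability is asked of its conditional mean $\bar y$. We put
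\[\Lambda(y\mid W)=\tfrac12\log\det K\in[-\infty,\infty).\]
For an operator field $A$ over $W$, the series defining $A(y-\bar y)$ converge in $L^2$. Limits of Gaussian vectors are Gaussian, and their covariances converge. Hence $(y,A(y-\bar y))$ is Gaussian over every factor containing $W$ over which $y$ is Gaussian.

\begin{definition}
Let $y$ be Gaussian over $W$, let $a$ be a countably valued field on $W$, and let $V^a$ be channels. A field $o$ is an \define{observation} of $y$ over $W$ if, given $W\vee y$, the $o_g$ are independent with laws $V^{a_g}(y_g)$, and the \define{cost} $H(o_e\mid a_e)$ is finite. A \define{tower} is a finite composition of extensions of the form $W\vee o\to W$. Its cost is the sum of the costs of its steps.
\end{definition}

The field $y$ is auxiliary and is not part of $W\vee o$. Different steps of a tower may use unrelated Gaussian fields. Since $W\vee o$ is a factor of the product of $W$ with a Bernoulli shift, a tower over a free ergodic system is free and ergodic. Towers are also stable under \define{base change}: if $Z\to W$ is a tower and $Y\to W$ is any extension, then the relatively independent joining $Z\times_WY\to Y$ is a tower of the same cost, because the conditional laws in the definition are unchanged.

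Given an observation $o$, let $R_g\ge0$ be the matrix whose square is the Hessian of $-\log V^{a_g}_{o_g}$. Let $R^{(m)}$ be the block diagonal operator field with blocks $\min(R_g,m)$. For bounded $R\ge0$ put
\[K[R]=K-KR(1+RKR)^{-1}RK=K^{1/2}(1+K^{1/2}R^2K^{1/2})^{-1}K^{1/2}.\]

\begin{lemma}\label{L-post}
If $o$ is an observation of $y$ over $W$, then $y$ is Gaussian over $W\vee o$. Its covariance is the decreasing limit of $K[R^{(m)}]$, and so is at most $K$.
\end{lemma}

\begin{proof}
For finite $F\subset G$, let $R_F$ have blocks $R_g$ on $F$ and $0$ elsewhere. By Bayes' formula, the law of $y$ given $W$ and $(o_g)_{g\in F}$ is Gaussian with covariance $K[R_F]$. Let $F\uparrow G$. By martingale convergence, $y$ is Gaussian over $W\vee o$ with covariance $\inf_FK[R_F]$. Now $K[R]$ is decreasing in $R^2$ and strongly continuous on bounded sets. Exchanging the infima over $F$ and $m$ gives the formula.
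\end{proof}

\begin{lemma}\label{L-det}
Let $(y,\tilde y)$ be Gaussian over $W$ with $\Lambda(y\mid W)>-\infty$. Let $o$ be an observation of $(y,\tilde y)$ whose channels depend only on the second component. Put $\Delta=\Lambda(y\mid W)-\Lambda(y\mid W\vee o)$. Then:
\begin{enumerate}
\item $0\le\Delta\le H(o_e\mid W)-H(o_e\mid a_e,\tilde y_e)$;
\item if the $\tilde y_g$ are independent given $W$, then $\Delta\ge H(o_e\mid W)-H(o_e\mid W\vee y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ and $D$ be the covariances of $y$ and $\tilde y$ over $W$. Write their cross covariance as $K^{1/2}A$, with $A$ bounded and with range in the closure of the range of $K$. Then $\Theta=D-A^*A$ is the covariance of $\tilde y$ over $W\vee y$. By Lemma~\ref{L-post}, the covariance of $y$ over $W\vee o$ is the decreasing limit of
\[K_m=K^{1/2}(1-UU^*)K^{1/2},\qquad U=AR(1+RDR)^{-1/2},\quad R=R^{(m)}.\]
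Since $1-U^*U=(1+RDR)^{-1/2}(1+R\Theta R)(1+RDR)^{-1/2}$, we get
\[\Delta=\lim_{m\to\infty}\tfrac12\big(\log\det(1+RDR)-\log\det(1+R\Theta R)\big)\ge0.\]
Both logarithms are nonnegative. The law of $\tilde y_e$ given $W$ is Gaussian both before and after conditioning on $o_e$. Computing their mutual information in two ways yields
\[\tfrac12\EE\log\det(1+R_eD_{e,e}R_e)=H(o_e\mid W)-H(o_e\mid a_e,\tilde y_e).\]
The same identity holds with $\Theta$ and $W\vee y$ in place of $D$ and $W$. Both assertions now follow from~\eqref{E-jensen} and monotone convergence, as $D$ is block diagonal in case (2).
\end{proof}

For an observation $o$ of $y$ with $\Lambda(y\mid W)>-\infty$, we define the \define{index}
\[\iota=H(o_e\mid a_e,y_e)+\Lambda(y\mid W)-\Lambda(y\mid W\vee o).\]
By Lemma~\ref{L-det} with $\tilde y=y$, it lies between $0$ and the cost.

\section{Gaussian observations are stably Bernoulli}\label{S-iso}

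The goal of this section is the following result.

\begin{theorem}\label{T-obs}
Let $W$ be free and ergodic and let $Z=W\vee o$, where $o$ is an observation of index $\iota$. For every $\varepsilon>0$ there are $s,t\ge0$ with $s\le\varepsilon$ and $|t-\iota|\le\varepsilon$ such that $Z\times B_s\cong W\times B_t$.
\end{theorem}

We shall deduce it from Propositions~\ref{P-step} and~\ref{P-tower}. First we show that a Gaussian field is close to an independent one on a sparse set. It matters that the size of this set depends only on the norm of the covariance.

\begin{lemma}\label{L-sparse}
Let $W$ be free, let $0\le K\le C$ be an operator field on $\ell^2(G,\RR^d)$, let $U\subset W$ have positive measure, and let $m\in\NN$. There is $S\subset U$ with $\PP(S)\ge\PP(U)/(2m)$ and
\[\EE\Big[\sum_{g\in S\setminus\{e\}}\|K_{e,g}\|_{\rm HS}^2\,;\,S\Big]\le\frac{6dC^2}{m}\,\PP(S).\]
\end{lemma}

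\begin{proof}
Give the pair $\{w,g^{-1}w\}$, $g\ne e$, the weight $\|K(w)_{e,g}\|_{\rm HS}^2$. This is symmetric, and the total weight at each point is at most $dC^2$. Choose a finite symmetric $F\subset G\setminus\{e\}$ such that the weights with $g\notin F$ contribute at most $dC^2\PP(U)/m$ to the integral over $U$. By freeness, $U$ is a countable disjoint union of sets none of which contains two $F$-neighbors. Go through these sets in order. Give each point the first of $m$ colors which minimizes its weight to previously colored $F$-neighbors of that color. This weight is at most $dC^2/m$.

By invariance of the measure, the integral over $U$ of the weight to points of the same color is at most $3dC^2\PP(U)/m$. The color classes of measure at least $\PP(U)/(2m)$ cover at least half of $U$. One of them is therefore as required.
\end{proof}

\begin{lemma}\label{L-diag}
Let $y$ be Gaussian over $W$ with covariance $K$, let $S\subset W$ be an event, and let $\gamma>0$. Write the compression of $K$ to $\ell^2(S,\RR^d)$ as $D+E$, where $D$ is its block diagonal. There is a field $\tilde y$ vanishing off $S$, which is an affine function over $W$ of $y$ and of independent Gaussian noise, such that:
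\begin{enumerate}
\item given $W$, the $\tilde y_g$ are independent, and $\tilde y_g$ has the law of $y_g$ for $g\in S$;
\item on $S$ we have $\EE[\,|y_e-\tilde y_e|^2\mid W]\le2\big(d\tr(E^2)_{e,e}\big)^{1/2}+4d\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E=E_+-E_-$ be the decomposition into positive and negative parts, and put $M=D+E_++\gamma$. Then $D-DM^{-1}D\ge0$. Take independent standard Gaussian i.i.d.\ fields $\xi,\xi'$, and define on $S$
\[u=y-\bar y+(E_-+\gamma)^{1/2}\xi,\qquad \tilde y=\bar y+DM^{-1}u+(D-DM^{-1}D)^{1/2}\xi'.\]
The covariances of $u$ and $\tilde y$ are $M$ and $D$, which gives (1). Their cross covariance is $D$, so $u-(\tilde y-\bar y)$ has covariance $E_++\gamma$. Also $u-(y-\bar y)$ has covariance $E_-+\gamma$. The expectation in (2) is thus at most $2\tr|E|_{e,e}+4d\gamma$, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{proposition}\label{P-step}
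Let $W$ be free and ergodic, let $o$ be an observation of cost $c$, let $Z=W\vee o$, and let $\delta>0$. There are an extension $Z'\to Z$ and a factor $W\subset W'\subset Z'$ such that:
\begin{enumerate}
\item $W'\to W$ is Bernoulli of entropy $t\le c$;
\item $Z'\to W'$ and $Z'\to Z$ are towers of cost at most $\delta$;
\item there is a field $\tilde o$ on $W'$ with $\PP(\tilde o_e\ne o_e)\le\delta$;
\item if the index $\iota$ of $o$ is defined, then $|t-\iota|\le2\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $y$, $a$ and $V^a$ be the data of the observation, and let $C$ bound the covariance of $y$. Take $\eta$ and $Q^a$ from Lemma~\ref{L-couple} for $(a_e,y_e)$ and $\delta$. Conditioning $Q^a$ on $o$ gives the weights $Q^a_j(v,\tilde v)/V^a_o(v)$. These are bounded quotients of Gaussian functions, so they form a channel $Q^{a,o}$. Conditioning on $\tilde o$ likewise gives a channel $\tilde Q^{a,\tilde o}$. Choose $m,N\in\NN$ and $\gamma>0$ with
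\begin{equation}\label{E-error}
2dC\Big(\sqrt{6/m}+\big(1-\tfrac1{2m}\big)^{N-1}\Big)+4d\gamma\le\eta.
\end{equation}

\emph{Construction.} Starting from $Z\vee y$ and $W_0=W$, we perform $N$ steps. Before step $i$, the field $y$ will be Gaussian over $W_{i-1}$ with covariance at most $C$. Step $i$ is as follows.
\begin{itemize}
\item Let $U$ be the complement of $S_1\cup\dots\cup S_{i-1}$. If $i<N$ and $U$ is not null, choose $S_i\subset U$ in $W_{i-1}$ by Lemma~\ref{L-sparse}. Otherwise put $S_i=U$.
\item Apply Lemma~\ref{L-diag} to $y$, $W_{i-1}$ and $S_i$, with fresh noise, to get $\tilde y^i$.
\item Given everything so far, draw $j_g$ from $Q^{a_g,o_g}(y_g,\tilde y^i_g)$, independently for $g\in S_i$. This determines $\tilde o_g$. Let $j^i,\tilde o^i$ be these fields, extended by a dummy symbol off $S_i$. Put $W_i=W_{i-1}\vee\tilde o^i$.
\end{itemize}
Let $\mathcal G_i=W_i\vee y\vee\tilde y^1\vee\dots\vee\tilde y^i$ and $\mathcal H_i=\mathcal G_i\vee j^1\vee\dots\vee j^i$. We verify the following by induction.
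\begin{itemize}
\item[(a)] Given $\mathcal H_i$, the $o_g$ with $g\notin S_1\cup\dots\cup S_i$ are independent with laws $V^{a_g}(y_g)$.
\item[(b)] Given $\mathcal G_i$, the $j_g$ with $g\in S_l$, $l\le i$, are independent with laws $\tilde Q^{a_g,\tilde o_g}(y_g,\tilde y^l_g)$.
\item[(c)] The field $(y,\tilde y^1,\dots,\tilde y^i)$ is Gaussian over $W_i$, and the covariance of $y$ is at most $C$.
\end{itemize}
The field $\tilde y^i$ is a function of $\mathcal G_{i-1}$ and fresh noise. So (a) and (b) for $i-1$ persist when it is added to the conditioning. Given $\mathcal H_{i-1}\vee\tilde y^i$, the $j_g$ with $g\in S_i$ therefore have laws $Q^{a_g}(y_g,\tilde y^i_g)$, and are independent of each other and of the unused $o_g$. This gives (a). These laws are measurable with respect to $\mathcal G_{i-1}\vee\tilde y^i$, so over this factor $j^i$ is independent of $j^1,\dots,j^{i-1}$. Conditioning further on $\tilde o^i$ gives (b). Finally, $\tilde o^i$ is an observation of $(y,\tilde y^1,\dots,\tilde y^i)$ over $W_{i-1}$, with laws $V^{a_g}(\tilde y^i_g)$ on $S_i$. Its cost is finite by Lemma~\ref{L-diag}(1). Lemma~\ref{L-post} gives (c).

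Assemble the pieces into fields $\tilde y,\tilde o,j$ on all of $G$. Put $W'=W_N$ and $Z'=W\vee j$. Then $Z'$ contains both $Z$ and $W'$. By Lemma~\ref{L-diag}(1), the pairs $(a_e,\tilde y_e)$ and $(a_e,y_e)$ have the same law on each $S_i$, and hence overall. Lemmas~\ref{L-sparse} and~\ref{L-diag}, together with the bound $\tr(E^2)_{e,e}\le dC^2$ on $S_N$, show that $\EE|y_e-\tilde y_e|^2$ is at most the left side of~\eqref{E-error}. So Lemma~\ref{L-couple}(2) applies to $j_e$. In particular (3) holds.

\emph{Proof of (1).} The $\tilde o^i_g$ are independent given $W_{i-1}$. By Lemma~\ref{L-indep}, $W'\to W$ is Bernoulli of entropy
\[t=\sum_iH(\tilde o^i_e\mid W_{i-1})\le H(\tilde o_e\mid a_e)=c.\]

\emph{Proof of (2).} By (b) and (c), $j$ is an observation of $(y,\tilde y)$ over $W'$, of cost $H(j_e\mid a_e,\tilde o_e)\le\delta$. Next put $Z_0=Z$ and $Z_i=Z_{i-1}\vee j^i$, so that $Z_i\supset W_i$ and $Z_N=Z'$. The field $y$ is Gaussian over $Z_0$ by Lemma~\ref{L-post}. If it is Gaussian over $Z_{i-1}$, then so is $(y,\tilde y^i)$. By construction $j^i$ is then an observation of $(y,\tilde y^i)$ over $Z_{i-1}$, with channels indexed by $(a,o,1_{S_i})$. Hence $y$ is Gaussian over $Z_i$. The costs of these observations add up to at most $H(j_e\mid a_e,o_e)\le\delta$.

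\emph{Proof of (4).} Put $h=H(o_e\mid a_e,y_e)=H(\tilde o_e\mid a_e,\tilde y_e)$. Summing Lemma~\ref{L-det} over the steps $W_i\to W_{i-1}$ gives
\[t-H(\tilde o_e\mid a_e,y_e)\le\Lambda(y\mid W)-\Lambda(y\mid W')\le t-h.\]
Moreover $H(\tilde o_e\mid a_e,y_e)\le h+H(j_e\mid a_e,o_e)\le h+\delta$. Applying Lemma~\ref{L-det}(1) to the two towers in (2) shows that $\Lambda(y\mid W')$ and $\Lambda(y\mid Z)$ both lie in $\Lambda(y\mid Z')+[0,\delta]$. Thus $|t-\iota|\le2\delta$.
\end{proof}

\begin{proposition}\label{P-tower}
Let $W$ be free and ergodic, let $Z\to W$ be a tower of cost $c$, let $\Xi\subset L^2(Z)$ be finite, and let $\delta>0$. There are $Z'$ and $W'$ satisfying (1) and (2) of Proposition~\ref{P-step} such that every element of $\Xi$ is within $\delta$ of $L^2(W')$.
\end{proposition}

\begin{proof}
For a single observation, approximate the elements of $\Xi$ by bounded functions of $W$ and finitely many $o_g$. Apply Proposition~\ref{P-step} with a sufficiently small parameter, and replace $o$ by $\tilde o$.

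In general we use induction on the length. Write the tower as $Z\to Y\to W$, where $Z\to Y$ is a single observation. Applying the first case to $Z\to Y$, $\Xi$ and $\delta/3$ gives an extension $Z_1\to Z$ and a Bernoulli extension $Y\vee b\subset Z_1$ of $Y$. Each element of $\Xi$ is within $\delta/2$ of a finite sum $\sum_l\xi_l\beta_l$, where $\xi_l\in L^2(Y)$ and $\beta_l$ is a bounded function of $b$. Now apply the induction hypothesis to $Y\to W$, all the $\xi_l$, and a parameter $\delta'\le\delta/2$ with $\delta'\sum_l\|\beta_l\|_\infty\le\delta/2$ for each of these sums. This gives $Y_1\to Y$ and $W\subset W_1\subset Y_1$.

Put $Z'=Z_1\times_YY_1$ and $W'=W_1\vee b$. The field $b$ is independent of $Y_1$, so (1) and the approximation hold. Finally consider
\[Z'\to Z_1\to Z\qquad\text{and}\qquad Z'\to Y_1\vee b\to W_1\vee b.\]
The four arrows are base changes of $Y_1\to Y$, $Z_1\to Z$, $Z_1\to Y\vee b$ and $Y_1\to W_1$, respectively. This gives (2).
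\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-obs}]
Choose $\delta_0,\delta_1,\ldots>0$ with $\sum_i\delta_i\le\varepsilon/4$, and put $\delta_{-1}=0$. Proposition~\ref{P-step} with parameter $\delta_0$ gives a system $Z_1$ and a Bernoulli extension $W_1\subset Z_1$ of $W$, with entropy within $2\delta_0$ of $\iota$. Put $Y_1=Z$. Both $Z_1\to W_1$ and $Z_1\to Y_1$ are towers of cost at most $\delta_0$.

At stage $i\ge1$ apply Proposition~\ref{P-tower} with parameter $\delta_i$, to $Z_i\to Y_i$ if $i$ is odd and to $Z_i\to W_i$ if $i$ is even. As $\Xi$ take the first $i$ terms of fixed dense sequences in each of $L^2(Z_1),\dots,L^2(Z_i)$. We obtain $Z_{i+1}$ and a Bernoulli extension of one of $Y_i,W_i$; the other factor is left unchanged. Call the resulting factors $Y_{i+1},W_{i+1}$. Then $Z_{i+1}$ is a tower over both. Over the enlarged factor its cost is at most $\delta_i$, and over the other the cost has grown by at most $\delta_i$. Consequently the tower treated at stage $i$ has cost at most $\delta_{i-1}+\delta_{i-2}$, and the entropies added in all these stages sum to at most $\varepsilon/2$.

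By the choice of the sets $\Xi$, each of $\bigvee_iY_i$ and $\bigvee_iW_i$ is the whole inverse limit of the $Z_i$. The first is $Z\times B_s$ with $s\le\varepsilon$. The second is $W\times B_t$ with $|t-\iota|\le\varepsilon$.
\end{proof}

\section{Stable Bernoullicity of principal algebraic actions}\label{S-alg}

We now realize one system as an observation in two different ways.

\begin{proof}[Proof of Theorem~\ref{T-stable}]
We may assume $\varepsilon\le1$. Index the scalar coordinates by $i\in G\times\{1,\dots,n\}$. Let $x$ be Haar distributed on $X_f$. Independently, let $(\lambda'_i,y'_i)$ be i.i.d.\ copies of the pair in Lemma~\ref{L-circle}. The $y'_i$ are centered, square integrable, and uniform modulo $1$. Put
\[v=\hat x+T^{-1}y',\qquad W_2=x\vee\lambda',\]
where the series converge in $L^2$. The field $v$ is Gaussian over $W_2$. Given all these variables, draw pairs $(\lambda_i,z'_i)$ with $z'_i\in\ZZ$, independently and with probabilities $\gamma_{\lambda_i}(v_i+z'_i)$. Put
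\[y=v+z',\qquad z=Ty-y'=T(\hat x+z'),\qquad Z=W_2\vee\lambda\vee z'.\]
Note that $z$ is integer-valued.

Let $\omega$ be $v$ modulo $1$. We claim that $\omega$ is Haar distributed on $(\TT^n)^G$. Let $m\ne0$ be a finitely supported integer vector. If $m$ does not annihilate $X_f$, then averaging over $x$ gives $\EE e^{2\pi\mathrm{i}\langle m,v\rangle}=0$. Otherwise $m=T^*m'$ for a finitely supported integer vector $m'\ne0$. Then $\langle m,v\rangle\equiv\langle m',y'\rangle$ modulo $1$, and the expectation is again zero. This proves the claim.

The conditional law of $(\lambda_i,y_i)$ depends only on $\omega_i$. So the $(\lambda_i,y_i)$ are also i.i.d.\ copies of the pair in Lemma~\ref{L-circle}. In particular $\EE(z'_i)^2\le C_1(1+\|f^{-1}\|)^2$ for an absolute constant $C_1$. An integer variable with second moment at most $M$ has entropy at most $\frac12\log(2\pi \mathrm{e}(M+\frac1{12}))$. Hence $(\lambda,z')$ is an observation of $v$ over $W_2$, of cost at most $n\log(C_2(1+\|f^{-1}\|))$ with $C_2$ absolute.

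Let $W_1$ be the factor generated by $\lambda$. Since $y$ and $y'$ are both centered and i.i.d., we have $T^{-1}z=y-T^{-1}y'=\hat x+z'$, with convergence in $L^2$. Thus $z$ and $(x,z')$ determine each other, and $Z=W_1\vee\lambda'\vee z$.

Given $(\lambda',y')$, the point $\omega$ is uniform on the coset $\{\omega:T\omega\equiv y'\}$ of $X_f$. This law depends only on $y'$ modulo $1$, which equals $T\omega$. So the law of $(\lambda',y')$ given $\omega$ is its law given $y'$ modulo $1$. Furthermore $(\lambda,y)$ determines $\omega$, and is independent of $(\lambda',y')$ given $\omega$. Therefore, given $(\lambda,y)$, the pairs $(\lambda'_i,z_i)$ are independent with probabilities
\[\gamma_{\lambda'_i}\big((Ty)_i-z_i\big).\]
As $z_i$ has finite variance, $(\lambda',z)$ is an observation of $Ty$ over $W_1$.

Put $b=H(\lambda_e)$. We have $W_1\cong B_b$ and $W_2\cong X_f\times B_b$, so both are free. Since $Z\to W_1$ is a tower, $Z$ and its factor $W_2$ are ergodic.

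Let us compare the two indices. Every coordinate of $v$ and of $Ty$ is uniform modulo $1$, so the first terms of the indices have a common value $h$. Put $\Lambda_0=n\EE\log\sigma_{\lambda_i}$. Multiplicativity of the determinant gives
\[\Lambda(Ty\mid W_1)=\Lambda_0+\log\det f,\qquad \Lambda(v\mid W_2)=\Lambda_0-\log\det f.\]
Since $y-v$ is $Z$-measurable, also $\Lambda(Ty\mid Z)=\Lambda(v\mid Z)+\log\det f$. The indices over $W_1$ and $W_2$ are thus
\[\iota_1=h+\Lambda_0-\Lambda(v\mid Z),\qquad \iota_2=\iota_1-\log\det f.\]
Theorem~\ref{T-obs} with parameter $\varepsilon/4$ gives $Z\times B_{s_l}\cong W_l\times B_{t_l}$ for $l=1,2$. Hence
\[X_f\times B_{b+t_2+s_1}\cong Z\times B_{s_1+s_2}\cong B_{b+t_1+s_2}.\]
Take $s=b+t_2+s_1$ and $t=b+t_1+s_2$. Then $|t-s-\log\det f|\le\varepsilon$. The bound on $s$ follows because $b/n$ is an absolute constant and $\iota_2$ is at most the cost of $(\lambda,z')$.
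\end{proof}

\section{From homoclinic points to Bernoulli direct factors}\label{S-hom}

Write $|\cdot|$ for the distance to $0$ in $\TT$. A point $u\in(\TT^n)^G$ is \define{summable} if the distances of its coordinates to $0$ have finite sum. Switching between the two members of an asymptotic pair along a separated set is the device used in~\cite{CL,BGL} to produce combinatorial independence. To get a direct factor we need more: the set of switches must not change when they are operated.

\begin{proposition}\label{P-split}
Let $X\subset(\TT^n)^G$ be a closed invariant subgroup containing a nonzero summable point $u$. Let $Y$ be a free system such that $Y\times X$ is ergodic. Then $Y\times X\cong Z\times B_\delta$ for some system $Z$ and some $\delta>0$.
\end{proposition}

\begin{proof}
In this proof $x_g\in\TT$ denotes one fixed component of $x$ at $g$. Translating $u$ and choosing this component, we may assume $\alpha=u_e\ne0$. Take $c>0$ with $8c<|\alpha|$, and a finite symmetric $F\subset G$ with $\sum_{g\notin F}|u_g|\le c$. By freeness there is an event $S\subset Y$ of positive measure whose random set satisfies $h^{-1}g\notin F$ for distinct $g,h\in S$. Consequently, if $x'=x+\sum_{h\in S}m_h\,hu$ with $m_h\in\{0,\pm1\}$, then
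\begin{equation}\label{E-tail}
|x'_g-x_g-m_g\alpha|\le c\qquad(g\in S).
\end{equation}

Fix the set $S$. Say that $g\in S$ has \emph{type} $\beta\in\{0,1\}$ at $x$ if $|x_g-\beta\alpha|\le2c$. A \emph{move} selects any set of sites having a type, adds $gu$ for those of type $0$, and subtracts $gu$ for those of type $1$. Let $\sim$ be the equivalence relation on $X$ generated by moves.

\smallskip\noindent\textbf{Claim.} Fix $x$. Let $I_g=\{0,1\}$ if $|x_g|\le4c$, let $I_g=\{0,-1\}$ if $|x_g-\alpha|\le4c$, and let $I_g=\{0\}$ otherwise. Every $x'\sim x$ has the form $x+\sum_{g\in S}m_g\,gu$ with $m_g\in I_g$.
\smallskip

Suppose that $x'$ has this form, and that $x'+\sum_g\epsilon_g\,gu$ arises from it by a move or the inverse of a move. By~\eqref{E-tail}, $\epsilon_g=1$ implies $|x'_g|\le3c$, and $\epsilon_g=-1$ implies $|x'_g-\alpha|\le3c$. Let $\epsilon_g=1$, so that $|x_g+m_g\alpha|\le4c$. If $m_g=0$, then $1\in I_g$. If $m_g=-1$, the new coefficient is $0$. If $m_g=1$, then $|x_g|\le4c$ and so $|\alpha|\le8c$, which is false. The case $\epsilon_g=-1$ is symmetric. The claim follows by induction on the number of moves.

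Let $M(x)$ be the set of $g\in S$ which have a type at \emph{every} $x'\sim x$. It depends only on the class of $x$. The triples $(S,x,x')$ related by a move form a compact set, so those related by $\sim$ form a $\sigma$-compact set. Hence $\{(S,x):g\in S\setminus M(x)\}$ is $\sigma$-compact, and $M$ is Borel. It is also equivariant. If $e\in S$ and $|x_e|\le c$, then $e\in M(x)$ by the claim and~\eqref{E-tail}. Thus $\PP(e\in M)>0$.

Any subset of $M(x)$ can be selected in a move. Such a move preserves $M(x)$. By~\eqref{E-tail}, it reverses the types of the selected sites and preserves the types of the other sites of $M(x)$. Let $x^0$ be the result of selecting all sites of $M(x)$ of type $1$, and let $Z=Y\vee x^0$. Then $M$ is $Z$-measurable, and $x$ is recovered from $Z$ and the types on $M$.

For fixed $S$ and $g$, consider the map which moves the single site $g$ when $g\in M(x)$ and does nothing otherwise. It is a Borel involution and a piecewise translation, so it preserves the Haar measure. It fixes $x^0$ and reverses only the type of $g$. Hence, given $Z$, the types on $M$ are independent and uniform. Lemma~\ref{L-indep} now applies, with $\delta=\PP(e\in M)\log2$.
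\end{proof}

\begin{lemma}\label{L-free}
If $G\curvearrowright X_f$ is expansive and faithful, then it is free and $X_f$ contains a nonzero summable point.
\end{lemma}

\begin{proof}
Each $x\in X_f$ is $T^{-1}z$ modulo $1$ for the bounded integer vector $z=T\hat x$. Since $f^{-1}$ has entries in $\ell^1(G)$, truncating $z$ shows that summable points are dense in $X_f$. Given $g\ne e$, we can thus find a summable $u\in X_f$ with $gu\ne u$. The stabilizer of $u$ is finite.

Suppose the subgroup of points fixed by $g$ has positive measure. Then it is open, and so it contains $hu$ for all but finitely many $h$. For these $h$, the element $h^{-1}gh$ lies in the stabilizer of $u$. The centralizer of $g$ is therefore infinite. Choosing such an $h$ in the centralizer gives $gu=u$, a contradiction.
\end{proof}

\section{Applications}\label{S-app}

\subsection{Cartesian powers}

\begin{proof}[Proof of Theorem~\ref{T-main}]
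Write $X=X_f$. By Theorem~\ref{T-stable}, $X$ is a nontrivial factor of a Bernoulli shift. If $G$ is sofic, every such factor has positive sofic entropy~\cite{Kerr}, and the sofic entropy of $X$ is $\log\det f$~\cite{HayesD}. So $\det f>1$ in both cases.

Theorem~\ref{T-stable} now gives $X\times B_s\cong B_{s+h}$ with $h>0$. By induction,
\begin{equation}\label{E-absorb}
X^m\times B_r\cong B_{r+mh}\qquad(m\in\NN,\ r\ge s).
\end{equation}
In particular $X^2$ is ergodic. By Lemma~\ref{L-free} and Proposition~\ref{P-split} with $Y=X$, we have $X^2\cong Z\times B_\delta$ with $\delta>0$. Fix $l$ with $l\delta\ge s$. For every $m$ with $mh\ge s$, two applications of~\eqref{E-absorb} give
\[X^{2l+m}\cong Z^l\times B_{l\delta}\times X^m\cong Z^l\times B_{l\delta}\times B_{mh}\cong X^{2l}\times B_{mh}\cong B_{(2l+m)h}.\]

Finally, $T\colon X_{f^{k+1}}\to X_{f^k}$ is a homomorphism with kernel $X$. It has the equivariant Borel section which sends $x$ to $T^{-1}\hat x$ modulo $1$. Hence $X_{f^{k+1}}\cong X\times X_{f^k}$ as systems, and $X_{f^k}\cong X^k$ for all $k$.
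\end{proof}

\begin{corollary}
Let $G$ be sofic and let $X_f$ and $X_{f'}$ be expansive and faithful. Then $(X_f)^k\cong B_{k\log\det f}$ for all large $k$. Consequently $(X_f)^k\cong(X_{f'})^k$ for all large $k$ if and only if $\det f=\det f'$.
\end{corollary}

\begin{proof}
The sofic entropy of $(X_f)^k=X_{f\oplus\dots\oplus f}$ is $k\log\det f$~\cite{HayesD}, and that of $B_t$ is $t$~\cite{BowenS}. Apply Theorem~\ref{T-main}.
\end{proof}

\begin{remark}
For general groups the condition $\det f>1$ is not automatic. The preprint~\cite{OpenAI} constructs an integer matrix which is invertible over $\mathbb{Q}G$ and has determinant less than one. By Theorem~\ref{T-stable}, if a power of such an $X_f$ were Bernoulli, then two Bernoulli shifts of $G$ with different base entropies would be isomorphic.
\end{remark}

\subsection{Integer multiples}

The next consequence needs neither expansivity nor any condition on the group or the determinant.

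\begin{corollary}
Let $f\in M_n(\ZZ G)$ be invertible in $M_n(\mathcal LG)$. Then $G\curvearrowright X_{Nf}$ is Bernoulli for every integer $N\ge C_0(1+\|f^{-1}\|)$.
\end{corollary}

\begin{proof}
Multiplication by $N$ maps $X_{Nf}$ to $X_f$, with kernel $((\ZZ/N\ZZ)^n)^G$ and equivariant Borel section $x\mapsto\hat x/N$. Thus $X_{Nf}\cong X_f\times B_{n\log N}$, and Theorem~\ref{T-stable} applies.
\end{proof}

Our proof uses many copies of $X_f$ because the Bernoulli factor supplied by Proposition~\ref{P-split} may be much smaller than the one required by Theorem~\ref{T-stable}. We do not know whether this can be avoided.

\begin{question}
Can one always take $k=1$ in Theorem~\ref{T-main}?
\end{question}

\end{document}
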